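\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corol}[equation]{Corollary}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{defn}[equation]{Definition}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ch}{\mathrm{ch}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\holim}{holim}

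\begin{document}
\title{On Selmer groups in families of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the Poonen--Rains formula for the moments of $\ell$-Selmer groups over $\FF_q(z)$ in families of abelian varieties of any dimension parametrized by a weighted projective space. The prime $\ell$ is odd and satisfies two monodromy conditions, $q$ is fixed and of large characteristic, and the average is over the members with squarefree discriminant. The theorem applies to Jacobians of hyperelliptic curves of every genus and of plane curves of every degree.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{$\ell$-Selmer group} of an abelian variety $J$ over a global field $K$ is
$$\Sel_\ell J=\ker\Big(H^1(K,J[\ell])\to\prod_vH^1(K_v,J)\Big).$$
It is a finite vector space over $\FF_\ell$, and it is an extension of the $\ell$-torsion of the Tate--Shafarevich group $\Sha(J)$ by $J(K)/\ell J(K)$. Poonen and Rains \cite{PR} proposed a distribution for it, under which $|\Sel_\ell J|^k$ has average
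$$m_k=(1+\ell)(1+\ell^2)\cdots(1+\ell^k).$$
They conjectured this distribution for elliptic curves, and also for Jacobians of the curves $y^2=f(x)$ with $f$ of any fixed odd degree.

Little is known in dimension greater than one. For hyperelliptic Jacobians the first moment was found for $\ell=2$ by Bhargava and Gross \cite{BG} (see \cite{D} for function fields), and for $\ell=3$ in genus two by Romano and Thorne \cite{RT}. These results, like those of \cite{BH,BSW} on elliptic curves, rest on orbit parametrizations which are available only for small $\ell$. Over function fields, \cite{L,FLR} treat every $\ell$ for elliptic curves, but let $q$ tend to infinity before the height does. The work closest to ours is that of Landesman and Levy \cite{LL}, building on \cite{EL}. They obtain each moment for fixed large $q$ among the quadratic twists of one abelian variety. There the parameter space is a configuration space, so the theory of Hurwitz spaces applies. This is no longer so when the abelian variety varies in moduli.

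Here we compute the moments in families whose moduli vary. Take any principally polarized family over an open subset of a weighted projective space, and an odd prime $\ell$ for which the mod $\ell$ monodromy is absolutely irreducible and the generic Tamagawa numbers are prime to $\ell$. Theorem \ref{thm:moments} says that, among the members over $\FF_q(z)$ with squarefree discriminant, the average of $|\Sel_\ell|^k$ tends to
$$|S_q|^k\,m_k$$
as the height grows. Here $S_q$ is the group of Selmer classes present in the whole family; it is zero for hyperelliptic Jacobians. The characteristic of $\FF_q$ must be large in terms of the family, $\ell$ and $k$, so we do not obtain the whole distribution over a single field. The members that we leave out have density $O(1/q)$.

As in \cite{EVW}, the count comes from a vanishing theorem for cohomology in a range linear in the height (Theorem \ref{thm:van}). One step of its proof resembles the argument by which Etingof and Gra\~na \cite{EG} computed rack cohomology. They insert one extra letter and carry it across the others, which shows that a group acts trivially on cohomology. An averaging projector then splits the complex into its invariants and an acyclic summand. (For the role of this idea in Hurwitz spaces see \cite{RW,LL}.) Our analogue of the extra letter is a bubble, that is, a small rational curve attached to a given map from $\PP^1$ to the parameter space. We split the coefficient sheaf by averaging over a finite group attached to the neck of the bubble, and carrying many bubbles around $\PP^1$ removes the unwanted summands. A Lefschetz argument and a computation in a Heisenberg group show that every class of low degree is detected on such bubbles.

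\section{Definitions and notation}

Let $\Gm$ act on $\Aff^m$ with positive weights $w_1,\dots,w_m$. Let $\Delta$ be a squarefree weighted homogeneous polynomial of degree $\delta$ with integer coefficients, and let $U=\{\Delta\ne0\}$, over $\ZZ$ with finitely many primes inverted.

\begin{defn}\label{def:fam}
A \emph{family} is a nonzero $\Gm$-equivariant principally polarized abelian scheme $J\to U$. An odd prime $\ell$ is \emph{admissible} for it if:
\begin{enumerate}
\item the geometric monodromy group $\Gamma$ of $\cM=J[\ell]$ acts absolutely irreducibly on a fiber $M$;
\item if $\gamma$ is the local monodromy around a component of $\{\Delta=0\}$ over $\CC$, then the cokernel of $\gamma-1$ on the $\ell$-adic Tate module is torsion free.
\end{enumerate}
\end{defn}

We fix a family, an admissible $\ell$, and $k\ge1$. All constants depend only on these data. The prime $p$ is assumed to be large in terms of them, and we work over $\overline\FF_p$ unless we say otherwise.

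Put $V_d=\bigoplus_jH^0(\PP^1,\mathcal O(w_jd))$. We write its elements as tuples $\ph=(\ph_j)$ of polynomials in $z$, and put $h\cdot\ph=(h^{w_j}\ph_j)$ for a polynomial $h$. Let $X_d\subset V_d$ be the affine open set where $\Delta(\ph)$, a form of degree $\delta d$, has only simple zeros on $\PP^1$. The groups
$$H=H^1(\PP^1,j_*\ph^*\cM)$$
form a lisse $\Gm$-equivariant sheaf on $X_d$, with a nondegenerate symmetric pairing $(\,,)$ into $\FF_\ell$. Here and below $j$ denotes the evident open immersion.

\begin{defn}
The \emph{generic Selmer group} $S\subset H^1(U,\cM)$ consists of the classes which vanish on the inertia group of each component of $\{\Delta=0\}$. We write $S_q$ for its subgroup fixed by the Frobenius of $\FF_q$.
\end{defn}

Pullback gives a map $S\to H$.

Let $A=\FF_\ell^k$, and let $L$ be the sheaf of $F$-valued functions on $H\otimes A$. Here $F$ is a large finite field whose characteristic does not divide $p\ell\,|\mathrm O(H)|$. We fix a primitive $\ell$-th root of unity $\zeta\in F$. Give $\Omega=A\oplus A^*$ its symplectic form. For $x=(v,\chi)\in H\otimes\Omega$ put
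$$(\rho(x)\xi)(v')=\zeta^{(\chi,\,v'+v/2)}\,\xi(v'+v),\qquad \xi\in L.$$
This is the usual irreducible representation of the Heisenberg group of $H\otimes\Omega$. Two operators $\rho(x),\rho(x')$ commute exactly when $x\perp x'$, and $\rho$ is a homomorphism on isotropic subspaces. Also $g\rho(x)g^{-1}=\rho(gx)$ for $g\in\mathrm O(H)$.

The space $\Omega$ has $m_k$ Lagrangian subspaces $\la$. For each of them choose a Lagrangian complement $\la'$. Let $1_0\in L$ be the characteristic function of $0$. The vector $\theta_\la=\sum_{x\in H\otimes\la}\rho(x)1_0$ is fixed by $\mathrm O(H)$, and it is nonzero since its value at $0$ is a power of $\ell$. The vectors $\rho(v)\theta_\la$, $v\in H\otimes\la'$, belong to distinct characters of $H\otimes\la$. They therefore give an $\mathrm O(H)$-equivariant identification $L=F[H\otimes\la']$, which we call the \emph{$\la$-model}.

\begin{defn}
The \emph{standard part} of $L$ is $L^{\st}=\bigoplus_\la F[S\otimes\la']$, where the summand $\la$ is mapped to $L$ through the $\la$-model.
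\end{defn}

If $E\subset H$ is isotropic, then $L$ splits under the abelian group $E\otimes\Omega$. Using the symplectic form we write its characters as maps $c\in\Hom(E,\Omega)$. We call $c$ a \emph{charge} at $E$, and its image the \emph{span} of $c$. The vectors whose charges have span in $\la$ are those supported on $E^\perp\otimes\la'$ in the $\la$-model. For them the charge is the character of translation by $E\otimes\la'$.

Finally we recall how $H$ degenerates. A \emph{tree} of degree $d$ consists of a nodal curve $C$ of genus zero with one component (the \emph{trunk}) identified with $\PP^1$, a line bundle of total degree $d$ with nonnegative degree on each component, and sections $\ph_j$ of its $w_j$-th powers. We require the zeros of $\Delta(\ph)$ to be simple and different from the nodes. Trees form a smooth stack, in which the reducible ones form a divisor with normal crossings. Replacing a branch of degree $e$ attached at $t$ by the factor $(z-t)^e$ gives the usual contraction morphism to $[V_d/\Gm]$ (compare \cite{Gi}), and we pull the stack back to $V_d$.

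Near a tree, specialization embeds $H^1(C,j_*\ph^*\cM)$ in $H$. Changing the gluing at a node gives a map $\iota:M\to H$, whose image $E$ we call the \emph{neck} of the node. Its adjoint $e:H\to M$ is the monodromy of a class around the vanishing circle. By the Picard--Lefschetz formula \cite[XV]{SGA7}, the corresponding Dehn twist acts on $H$ by $1+\iota e$. The necks are isotropic and mutually orthogonal, and $H^1(C,j_*\ph^*\cM)$ is the orthogonal complement of their sum.

\section{The structure of $L$ near bubbles}

Fix $u\in U(\QQ)$, and for $y\in U$ let $c_y\in V_1$ be the curve $z\mapsto(u_j+y_jz^{w_j})$. The map $(y,z)\mapsto c_y(z)$ is smooth with irreducible fibers for $z\neq0$, and is constant for $z=0$. It follows that for general $y$ the curve $c_y$ lies in $X_1$ and $c_y^*\cM$ has monodromy $\Gamma$. Choose a squarefree homogeneous multiple $\Delta^+$ of $\Delta$, of degree $\delta^+$, such that this holds on $U^+=\{\Delta^+\ne0\}$. Choose a connected Galois cover of $[U^+/\Gm]$, with finite group $G$, which trivializes $\cM$, the classes in $S$, and the lisse sheaf
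$$D(y)=H^1_c(\Aff^1,j_*c_y^*\cM).$$
We make these choices in characteristic zero and reduce them modulo $p$.

Let $\mu(\ph)$ be the sum of the multiplicities of the multiple zeros of $\Delta^+(\ph)$, or $\infty$ if this form vanishes. Let $V_d(\alpha)$ be the set of $\ph$ such that $\mu(\ph)\le\alpha d$ and the pullback of the $G$-cover by $\ph$ is connected.

\begin{lemma}\label{lm:codim}
For $0<\alpha<1/|G|$ and large $d$, the set $V_d(\alpha)$ is open, and its complement has codimension at least $\alpha d/2\delta^+$.
\end{lemma}

\begin{proof}
The function $\mu$ is upper semicontinuous. A disconnected finite \'etale cover stays disconnected under specialization of the base curve, so $V_d(\alpha)$ is open.

By Bertini's theorem there is $\psi\in V_1$ with $\mu(\psi)=0$ and connected pullback. Map the space of pairs $\beta=(\beta_0,\beta_1)$ of binary forms of degree $d$ to $V_d$ by $\beta\mapsto\psi\circ\beta$. Every component of the complement of $V_d(\alpha)$ contains $0$. So its codimension is at least that of its preimage, and we may work with $\beta$.

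Suppose that $\mu(\psi\circ\beta)\le\alpha d$. Then $\beta$ defines a map $\PP^1\to\PP^1$ of degree at least $d/2$. If the pullback were disconnected, this map would factor through a cover of degree between $2$ and $|G|$, ramified over some zero of $\Delta^+(\psi)$. That would give $\mu\ge d/|G|$, which is false. So only the condition on $\mu$ matters.

Now $\Delta^+(\psi\circ\beta)$ is a product of $\delta^+$ pairwise independent linear combinations of $\beta_0,\beta_1$. Vanishing to order $n\ge2$ at a given point imposes at least $\max(2,n/\delta^+)$ conditions, and at least $n/2\delta^+$ conditions if the point may move. If $\mu>\alpha d$ we can select such orders with $\alpha d<\sum n\le\alpha d+2$, and then the conditions at different points are independent.
\end{proof}

Fix $\alpha=1/(4|G|)$. Let $r=2\lfloor\kappa d\rfloor$, where the constant $\kappa>0$ is so small that, with $w=\max w_j$,
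\begin{equation}\label{eq:r}
r\big((k+2)\delta^++1\big)\le\alpha d/2,\qquad rk(w+3)\le d/2 .
\end{equation}
For $T\subset\{1,\dots,r\}$ put $I_T=T\times\{1,\dots,k\}$. We call $I_i=I_{\{i\}}$ the $i$-th \emph{cluster}. Let $B=V_d(\alpha)\times\Aff^{rk}$, with points $(\ph,(t_a))$. Define $\widetilde W_T\to B$ by adding coordinates $\epsilon_a$, $a\in I_T$, subject to
$$\ph_j\equiv\epsilon_a^{w_j}u_j\pmod{(z-t_a)^{w_j}}\qquad(1\le j\le m).$$
Let $y_a$ be the point whose $j$-th coordinate is the coefficient of $(z-t_a)^{w_j}$ in $\ph_j$. Let $W_T\subset\widetilde W_T$ be the locus where, for $a\in I_T$, we have $\epsilon_a=0$ and $y_a\in U^+$, and these $t_a$ are distinct. On it $\ph=\prod_{a\in I_T}(z-t_a)\cdot\ph'$. Let $W_T^\circ\subset W_T$ be the open set where $\ph'\in X_{d-k|T|}$.

Blow up the loci $z-t_a=\epsilon_a=0$ in $\PP^1\times\widetilde W_T$. Over $W_T$ this gives the trunk $\ph'$ with the \emph{bubble} $c_{y_a}$ attached at $t_a$. Over $W_T^\circ$ these curves are trees, and near $W_T^\circ$ the preimage of $X_d$ is $\{\prod\epsilon_a\ne0\}$. Classes supported on the $a$-th bubble give subsheaves
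$$E_a\subset D_a=D(y_a)\subset H,$$
where $E_a$ is the neck. They are defined, and constant, \'etale locally near every point of $W_T$. (When the zeros on the trunk are not simple, extend $\ph^*\cM$ by zero there and use proper base change.) The sum $S+\sum_aD_a$ is direct, since $\ph'$ has monodromy $G$.

Let $K_T$ be the restriction to $W_T$ of $Rj_*L$, where $j$ is the inclusion of the preimage of $X_d$ in $\widetilde W_T$. We compute direct images with Godement resolutions. Then the $K_T$ form a strict diagram over the forgetful maps $W_{T'}\to W_T$, $T\subset T'$. Moreover subsheaves and projectors of $L$ defined near $W_T$ give subcomplexes and projectors of $K_T$.

For $i\in T$ let $P_{i,\la}$ be the projector onto the vectors whose charges at the $k$ necks of the $i$-th cluster have spans with sum exactly $\la$. These projectors commute. Put
$$P_i=\sum_\la P_{i,\la},\qquad K_T^{\ch}=\prod_{i\in T}P_i\cdot K_T .$$
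Let $K_T^{\st}$ be the complex obtained in the same way as $K_T$ from the sheaf
\begin{equation}\label{eq:st}
\bigoplus_\la\ \prod_{i\in T}P_{i,\la}\cdot F\Big[\Big(S\oplus\bigoplus_{a\in I_T}D_a\Big)\otimes\la'\Big].
\end{equation}
It maps to $K_T^{\ch}$, injectively if $T\ne\emptyset$. Restriction followed by the new projectors makes $K^{\ch}$ a diagram in $T$. The space $S+\sum D_a$ is orthogonal to the necks of any new cluster $i$. So $P_{i,\nu}$ kills the summand $\la$ of \eqref{eq:st} for $\nu\ne\la$, while $P_{i,\la}$ maps it injectively to the next such summand. Hence $K^{\st}\to K^{\ch}$ is a map of diagrams.

\begin{remark}\label{rm:inj}
The same observation for $T=\emptyset$ shows that $L^{\st}\to L$ is injective for large $d$.
\end{remark}

We next describe $B$ locally as a product. Let $b=(\ph,(t_a))$ be a geometric point of $B$, with strict henselization $B_{(b)}$. Let $s$ run over the points of $\PP^1$ which are multiple zeros of $\Delta(\ph)$ or are equal to some $t_a$. Over $B_{(b)}$, let $\Delta_s$ be the monic factor of $\Delta(\ph)$ whose zeros specialize to $s$.

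\begin{lemma}\label{lm:local}
There are strict henselizations $Y_s$ of affine spaces, and an essentially smooth map $B_{(b)}\to\prod_sY_s$, with the following properties.
\begin{enumerate}
\item The polynomial $\Delta_s$, the $t_a$ specializing to $s$, and the Taylor coefficients of $\ph$ of order at most $w$ at these $t_a$, all come from $Y_s$.
\item Let $\pi_s$ be the fundamental group of the locus $Y_s^\circ\subset Y_s$ where $\Delta_s$ is squarefree. Then the monodromy of $H$ over $B_{(b)}$ factors through $\prod_s\pi_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $Q_s=\Delta_s^2\prod_{t_a\to s}(z-t_a)^{w+1}$. As coordinates on $Y_s$ take these $t_a$ and the coefficients of the remainders of the $\ph_j$ modulo $Q_s$. The remainders determine the Taylor coefficients, and they determine $\Delta_s$ by Weierstrass preparation.

By \eqref{eq:r} we have $\sum\deg Q_s\le d$, so reduction of $V_d$ modulo the polynomials $Q_s(b)$ is surjective. The differential of our map in the direction $\dot\ph$ differs from this reduction by a term coming from the variation of $Q_s$. That term is divisible by $\Delta_s$ and depends only on $\dot\ph$ modulo $\Delta_s$. So the differential is the reduction followed by a unipotent map, and it is surjective.

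(2) Let $\cF=j_!\ph^*\cM$ on $\PP^1\times B_{(b)}$, and let $f$ be the projection to $B_{(b)}$. The sheaf $\cF$ is locally acyclic at all points of the closed fiber other than the points $s$. So there is a triangle
$$R\Gamma(\PP^1,\cF_b)\to Rf_*\cF\to\bigoplus_s\Phi_s,$$
whose first term is constant, and in which the complex of vanishing cycles $\Phi_s$ depends only on $\cF$ over the henselization at $s$. Smooth morphisms are locally acyclic, and locally $1$-aspherical for groups of order prime to $p$ \cite[XV]{SGA4}. Since $p\nmid|\Gamma|$, the sheaf $\cF$ near $s$ comes from $\PP^1\times Y_s$. Thus $\Phi_s$ comes from $Y_s$.

We have $H^2(\PP^1,\cF_b)=0$, as $\ph$ has full monodromy. So over $X_d$ the sheaf $R^1f_*\cF$ is a sum of subsheaves, each an extension of some $\mathcal H^1\Phi_s$ by a constant sheaf. By local acyclicity each of these extensions comes from $Y_s^\circ$. Finally, $H$ is a quotient of $R^1f_*\cF$.
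\end{proof}

Apply the lemma at a point of $W_T$. Every subquotient of $L$ near that point is a sum of external tensor products. The open set $W^\circ_T$ is cut out by the conditions $Y_s^\circ$ for the $s$ different from the $t_a$, $a\in I_T$. Smooth base change and the K\"unneth formula therefore give
\begin{equation}\label{eq:open}
R\Gamma(W_T,K_T^{\ch}/K_T^{\st})=R\Gamma(W_T^\circ,K_T^{\ch}/K_T^{\st}).
\end{equation}

The following lemma says that no invariant vector is lost when we apply $P_i$.

\begin{lemma}\label{lm:charge}
Suppose that, at the point $b$, we have $\ph=(z-s)^{k+2}\cdot\ph'$ and $t_a=s$ for all $a\in I_i$. Then there is a geometric point of $W_{\{i\}}\times_BB_{(b)}$ at which $P_i$ is injective on $L^{\pi_s}$.
\end{lemma}

\begin{proof}
Passing to a generization of $b$ only decreases the local monodromy, so we may take $\ph'$ generic. Put $y=\ph'(s)$. All trees with trunk $\ph'$ and one branch of degree $k+2$ at $s$ contract to $\ph$. Let $E_0$ be the neck at $s$. For an irreducible branch we have $E_0^\perp=D+D'$, where $D$ and $D'$ are the groups $H^1_c$ of the branch and of the trunk, with the node removed. Let $\Gamma_D$ be the monodromy group of $D$ as the branch varies. Every element of $\Gamma_D$ is induced by an element of $\pi_s$ acting trivially on $D'$.

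Degenerate the branch into the curve $c_y$ with $k+1$ components of degree one attached to it. Let $\iota_1,\dots,\iota_{k+1}:M\to D$ define their necks $E_1,\dots,E_{k+1}$. We claim that $\Gamma_D$ contains:
\begin{enumerate}
\item[(a)] the maps $\Theta=1+\iota_a\gamma e_{a'}+\iota_{a'}\gamma^{-1}e_a$, for $a'\ne a$ and $\gamma\in\Gamma$;
\item[(b)] for each $a$, an element $g_a$ which fixes $\iota_{a'}$ for $a'\neq a$, and for which $g_aE_a$ is not orthogonal to $E_a$.
\end{enumerate}
The claim concerns a single family of finite type, independent of $d$. As $p$ is large, it suffices to check it over $\CC$.

Moving the $a$-th node along a loop in $c_y$ replaces $\iota_a$ by any prescribed $\iota_a\gamma$ and fixes the other necks. After such a move, turn the nodes $a$ and $a'$ around each other. This gives the Dehn twist about a circle enclosing both, whose neck is $\iota_{a'}+\iota_a\gamma$. Dividing by the Dehn twists at $a$ and $a'$ gives (a).

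For (b), deform the $a$-th component into a second copy of $c_y$, attached to the first at corresponding points. This is possible because the curves of degree one with a given value at the node form an irreducible family. Smooth the union to a double cover of $c_y$ with two nearby branch points. The vanishing circle is the preimage of a short arc joining them. Now move one branch point around a zero of $\Delta(c_y)$ with monodromy $\gamma\neq1$. The new circle meets the old one at the two ramification points, with opposite signs. The pairing between the two necks is therefore $\pm\langle x,(1-\gamma^{\pm1})x'\rangle$ for $x,x'\in M$, which is not identically zero. The other nodes can be carried along and then moved back so as to restore their necks. This proves (b).

Let $\xi\ne0$ be fixed by $\pi_s$, and let $\xi_0$ be a nonzero component of $\xi$ with a definite charge at $E_0$. It is fixed by the above lifts of $\Gamma_D$. An isometry which is trivial on $E_0^\perp$ acts on this eigenspace by a scalar, since the Heisenberg group of $E_0^\perp\otimes\Omega$ acts irreducibly there. Hence $\xi_0$ is an eigenvector of each $\Theta$, now defined on all of $H$ by the formula in (a).

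We choose successively a nonzero component $\xi_a$ of $\xi_{a-1}$ with a definite charge $c_a\in M\otimes\Omega$ at $E_a$. Let $\Omega_a$ be the sum of the spans of $c_1,\dots,c_a$. The vector $\xi_{a-1}$ is fixed by $g_a$. So if it is an eigenvector of $E_a\otimes\Omega'$ for a subspace $\Omega'\subset\Omega$, it is also an eigenvector of $g_aE_a\otimes\Omega'$. These two groups must then commute, and by (b) the space $\Omega'$ is isotropic. We use this twice.

First, the formula for $\rho$ shows that $\Theta$ acts as $\rho(\pm\iota_a\gamma c_{a'})$ on vectors with charge $c_{a'}$ at $E_{a'}$. By absolute irreducibility, the elements $\gamma c_{a'}$ with $a'<a$ span $M\otimes\Omega_{a-1}$. So $\xi_{a-1}$ is an eigenvector of $E_a\otimes\Omega_{a-1}$, and $\Omega_{a-1}$ is isotropic for $a\le k+1$.

Second, if $\Omega_{a-1}$ is not Lagrangian, then $\Omega_{a-1}^\perp$ is not isotropic. So $\xi_{a-1}$ is not fixed by $E_a\otimes\Omega_{a-1}^\perp$, and we can choose $c_a$ with $\Omega_a\neq\Omega_{a-1}$. With these choices $\Omega_k$ is Lagrangian.

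To finish, smooth the last node, deform the first $k$ components into bubbles of the form $c_{y_a}$, and smooth the node at $s$. This preserves $E_1,\dots,E_k$. It gives a point of $W_{\{i\}}\times_BB_{(b)}$, independent of $\xi$, at which $P_i\xi\neq0$.
\end{proof}

Now we move the bubbles. This step resembles the homotopy and averaging argument of \cite{EG}.

\begin{lemma}\label{lm:conf}
Let $\cF_1,\dots,\cF_n$ be lisse sheaves on a smooth connected curve $\Sigma$, at least $n'$ of which have no invariants. Then $\cF_1\boxtimes\dots\boxtimes\cF_n$ has no cohomology in degrees less than $n'/2$ on the space of $n$ distinct ordered points of $\Sigma$.
\end{lemma}

\begin{proof}
Use the Leray spectral sequence for the inclusion in $\Sigma^n$, as in \cite{T}. Its terms are indexed by the partitions of $\{1,\dots,n\}$. A block $\beta$ contributes copies of $H^\bullet(\Sigma,\bigotimes_{a\in\beta}\cF_a)$, with degrees raised by $|\beta|-1$. A block with at least two elements thus contributes degree at least $|\beta|/2$, and a singleton without invariants contributes degree at least $1$.
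\end{proof}

\begin{prop}\label{pr:move}
For $T\neq\emptyset$ and $n<|T|/2m_k$ we have $H^n(W_T,K_T^{\ch}/K_T^{\st})=0$.
\end{prop}

\begin{proof}
By \eqref{eq:open} we may work on $W_T^\circ$. The complex $K_T^{\ch}$ is a direct sum indexed by the choices of a Lagrangian for each $i\in T$. Fix one summand. Some $\la$ is chosen on a set $T'\subset T$ with $|T'|\ge|T|/m_k$, and we use the $\la$-model.

The cohomology sheaves of $K_T$ on $W^\circ_T$ are sums of copies of the sheaf of functions on the orbits of the Dehn twists in $H\otimes\la'$. By the theory of tame covers of nodal curves \cite{ACV}, such an orbit is an isomorphism class of the following data: a torsor $\bar v$ under $j_*\cM\otimes\la'$ on the trunk minus the nodes, a torsor on each punctured bubble with matching monodromy at the node, and a gluing at each node. If the monodromy at a node is zero, the gluing is an isomorphism between the two fibers.

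Split $\prod_{i\in T'}P_{i,\la}K_T$ into the part where $\bar v\in S\otimes\la'$ and the part $K'$ where it is not. If $T'=T$, the first part is the summand $\la$ of $K_T^{\st}$. If $T'\ne T$, some charge has span outside $\la$. Then $\bar v$ is ramified at the corresponding node, so our summand is a summand of $K'$. In both cases it suffices to treat $K'$.

Fix $\ph'$ and the $t_a$ with $a\notin I_{T'}$. The remaining $t_a$ run over all distinct points of a curve $\Sigma$, obtained from $\ph'^{-1}(U^+)\subset\Aff^1$ by removing the fixed nodes. At the moving nodes the monodromy is zero, so $\bar v$ and the data at the fixed nodes stay constant. Along this fiber the cohomology sheaves of $K'$ are thus sums of sheaves $\boxtimes_{a\in I_{T'}}\cF_a$. Here $\cF_a$ consists of functions on the set of torsors on the bubble glued to the fiber of $\bar v$ at $t_a$, with charges of a prescribed span $\la_a\subset\la$. In each cluster the $\la_a$ have sum $\la$.

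Let $\widetilde\Sigma\to\Sigma$ be the pullback of the $G$-cover, which is connected. Over it $\bar v$ is a homomorphism $\pi_1(\widetilde\Sigma)\to M\otimes\la'$. Its image is stable under $\Gamma$, so it is $M\otimes A'$ for a subspace $A'\subset\la'$. We claim that $A'\ne0$. Otherwise $\bar v$ comes from $H^1(G,M)\otimes\la'$, and so from a class on $U^+$. Since $\mu(\ph)<d$, the trunk meets each component of $\{\Delta^+=0\}$ transversally at some point. The class therefore vanishes on the inertia group of each component. By purity it lies in $S\otimes\la'$, which was excluded.

Over $\widetilde\Sigma$ the sheaf $\cF_a$ is a sum of rank one sheaves, obtained by composing $\bar v$ with characters of span $\la_a$. Each cluster contains an $a$ such that $\la_a$ is not orthogonal to $A'$, and for this $a$ all of these sheaves are nontrivial. By Lemma \ref{lm:conf}, the cohomology of the fiber vanishes in degrees less than $|T'|/2$. As $W_T^\circ$ and the fibers are smooth, Poincar\'e duality and the Leray spectral sequence with compact supports give the same vanishing on $W_T^\circ$.
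\end{proof}

\section{Cohomology of Selmer covers}

Our main geometric result is the following.

\begin{thm}\label{thm:van}
There is $c>0$ such that $H^n(X_d,L/L^{\st})=0$ for all large $d$ and all $n\le cd$.
\end{thm}

We first record a consequence. The sheaves $L$ and $L^{\st}$ are defined by the same formulas over the Witt vectors of $F$, and $L^{\st}$ is a direct summand there by Remark \ref{rm:inj}. So the theorem also holds over the fraction field of that ring. Since $L^{\st}$ is constant, we obtain:

\begin{corol}
Each connected component of the finite \'etale cover $H\otimes A\to X_d$ has the same Betti numbers as $X_d$ in degrees at most $cd$. \hfill\qed
\end{corol}

The proof of the theorem needs one lemma of linear algebra. Homotopy limits below are taken over the subsets $T\subset\{1,\dots,r\}$ with $|T|\ge r/2$. The homotopy limit of a diagram $C$ is the total complex of $\prod_{T_0\subsetneq\dots\subsetneq T_n}C(T_n)$. It preserves lower bounds on cohomological degree.

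\begin{lemma}\label{lm:cube}
Let $C_i\to C_i'$, $1\le i\le r$, be maps of complexes of vector spaces with cohomology in nonnegative degrees, and suppose that they are injective on $H^0$. Put $C(T)=\bigotimes_{i\in T}C_i'\otimes\bigotimes_{i\notin T}C_i$. Then the cone of $C(\emptyset)\to\holim C(T)$ has no cohomology in degrees less than $r/2$.
\end{lemma}

\begin{proof}
Up to quasi-isomorphism, each map is a sum of shifts of the maps $F=F$, $F\to0$ and $0\to F$. The second type occurs only in positive degrees. So we may assume that the $i$-th map is of the first, second or third type according as $i$ lies in $R_1$, $R_2$ or $R_3$. Put $R=R_1\cup R_3$. The diagram is then a copy of $F$, in some degree at least $r-|R|$, on the sets $R_3\subset T\subset R$, and is zero elsewhere.

If $|R|<r/2$ the homotopy limit is zero and the assertion follows. Otherwise let $\mathcal P$ be the contractible poset of subsets of $R$ with at least $r/2$ elements. If $R_3=\emptyset$, our map is a quasi-isomorphism. If not, its source is zero, and its target is a shift of the cochain complex of $(\mathcal P,\mathcal P')$, where $\mathcal P'$ consists of the $T$ not containing $R_3$. The map $T\mapsto R_3\setminus T$ is a homotopy equivalence from $\mathcal P'$ to the $(|R|-r/2-1)$-skeleton of a simplex. So the relative cohomology lies in degree $|R|-r/2$, and the total degree is at least $r/2$.
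\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:van}]
Choose distinct points $s_1,\dots,s_r\in\Aff^1$, and put
$$Z=\prod_i(z-s_i)^{k+2}\cdot V_{d'}\subset V_d,\qquad d'=d-(k+2)r .$$
Embed $Z^\circ=Z\cap V_d(\alpha)$ in $B$ by setting $t_a=s_i$ for $a\in I_i$.

We first show that $Z^\circ$ detects cohomology. The complex $Q=Rj_*(L/L^{\st})$ on $V_d$ is equivariant for a contracting action of $\Gm$. So $R\Gamma(V_d,Q)$ and $R\Gamma(Z,Q)$ both equal its stalk at $0$. Since $Q[\dim V_d]$ is perverse and $Z$ is linear, $Q|_Z[\dim Z]$ lies in nonnegative perverse degrees. Its cohomology with support in $Z\setminus Z^\circ$ therefore vanishes, in the grading of $Q$, below the codimension of that set. By \eqref{eq:r}, $Z^\circ$ contains the image of $V_{d'}(\alpha/2)$. Lemma \ref{lm:codim} now gives
\begin{equation}\label{eq:lef}
H^n(X_d,L/L^{\st})\hookrightarrow H^n(Z^\circ,Q)\qquad\text{for }n<\alpha d'/4\delta^+ .
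\end{equation}

Let $\cE_T^{\ch}$ and $\cE_T^{\st}$ be the direct images on $B$ of $K_T^{\ch}$ and $K_T^{\st}$. For $T=\emptyset$ they are the pullbacks of $Rj_*L$ and $Rj_*L^{\st}$. We claim that, along $Z^\circ$, the cones of
\begin{equation}\label{eq:two}
\cE^{\ch}_\emptyset\to\holim\cE_T^{\ch},\qquad \cE^{\st}_\emptyset\to\holim\cE_T^{\st}
\end{equation}
have no cohomology sheaves in degrees less than $r/2$.

To see this, apply Lemma \ref{lm:local} at a point $b\in Z^\circ$. By part (1), the schemes $\widetilde W_T$ and $W_T$ over $B_{(b)}$ are pulled back from products of schemes over the $Y_s$. Let $N_i\subset H$ be the span of all $\pi_{s_i}$-translates of the necks of the $i$-th cluster. These necks are constant near the points of $W_{\{i\}}$ lying over the closed points of all the other $Y_s$. So they come from the factor $s_i$, and the other groups $\pi_s$ fix $N_i$ pointwise. Since the necks of one tree are mutually orthogonal, so are the spaces $N_i$.

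Thus $L$ is a representation of a product of finite groups, one for each $s$. The factor at $s$ is the image of $\pi_s$, extended by the Heisenberg group of $N_i\otimes\Omega$ when $s=s_i$. Decompose $L$ into external products $\bigotimes_sL_s$ of representations of these groups. The projector $P_i$ acts on the factor $L_{s_i}$ alone.

By smooth base change and the K\"unneth formula, the diagram of stalks $(\cE_T^{\ch})_b$ is a sum of diagrams $C(T)$, each tensored with a fixed complex in nonnegative degrees coming from the other points $s$. Here $C_i=R\Gamma(Y_{s_i}^\circ,L_{s_i})$, and $C_i'$ is the cohomology of the factor of $W_{\{i\}}$ over $Y_{s_i}$, with coefficients in the image of $P_i$ on $Rj_*L_{s_i}$. By Lemma \ref{lm:charge}, the map $C_i\to C_i'$ is injective on $H^0$.

The sheaf \eqref{eq:st} is already a sum of external products, indexed by $\la$ and by the elements of $S\otimes\la'$. For each of them $C_i=R\Gamma(Y_{s_i}^\circ,F)$, and the generator of $H^0(C_i)$ maps to $P_{i,\la}1_0\neq0$. In both cases Lemma \ref{lm:cube} proves the claim.

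Now let $n<r/4m_k$ and $x\in H^n(X_d,L)$, and pull $x$ back to $H^n(B,\cE^{\ch}_\emptyset)$. By Proposition \ref{pr:move}, its image in $H^n(B,\holim\cE_T^{\ch})$ comes from $H^n(B,\holim\cE_T^{\st})$. Restrict to $Z^\circ$ and use \eqref{eq:two}. We find that $x|_{Z^\circ}$ comes from $H^n(Z^\circ,Rj_*L^{\st})$, so its image in $H^n(Z^\circ,Q)$ is zero.

If $n$ is also in the range \eqref{eq:lef}, it follows that the map $H^n(X_d,L)\to H^n(X_d,L/L^{\st})$ is zero. But this map is surjective, because $L^{\st}$ is a direct summand of $L$. Both ranges are linear in $d$, and the theorem follows.
\end{proof}

\section{A relation with Selmer groups}

For $\ph\in X_d(\FF_q)$ let $J_\ph$ be the corresponding abelian variety over $\FF_q(z)$.

\begin{thm}\label{thm:moments}
Let $J\to U$ be a family, $\ell$ an admissible prime, and $k\ge1$. There is $p_0$ such that, for every finite field $\FF_q$ of characteristic $p>p_0$,
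$$\lim_{d\to\infty}\frac1{|X_d(\FF_q)|}\sum_{\ph\in X_d(\FF_q)}|\Sel_\ell J_\ph|^k=|S_q|^k\prod_{i=1}^k(1+\ell^i).$$
The convergence is exponentially fast.
\end{thm}

The set over which we average is large. By Poonen's theorem \cite{P}, the density of squarefree values of $\Delta$ over $\FF_q[z]$ is the product of the local densities, which are $1-O(|v|^{-2})$ at a place $v$. The condition at infinity removes a further proportion $O(1/q)$. Hence
\begin{equation}\label{eq:dens}
\liminf_{d\to\infty}|X_d(\FF_q)|/|V_d(\FF_q)|\ge1-O(1/q).
\end{equation}
We give the application to hyperelliptic curves first.

\begin{corol}\label{cor:hyp}
Fix $g\ge2$, an odd prime $\ell$, and integers $k,n\ge1$. Consider the Jacobians of the smooth curves
$$y^2=x^{2g+1}+a_2x^{2g-1}+\dots+a_{2g+1},\qquad a_i\in\FF_q[z],\quad\deg a_i\le2id,$$
as $d\to\infty$.
\begin{enumerate}
\item For large $p$, the average of $|\Sel_\ell|^k$ over the curves with squarefree discriminant tends to $\prod_{i=1}^k(1+\ell^i)$.
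\item Among all the curves, the upper density of those whose Jacobian has rank at least $2$ tends to $0$ as $p\to\infty$.
\item For large $p$, a positive proportion of the Jacobians have $\dim\Sha[\ell]\ge n$.
\end{enumerate}
The same holds for the curves $y^2=f(x)$, where $f$ has degree $2g+2$ and coefficients of degree at most $2d$.
\end{corol}

\begin{proof}
Give $a_i$ the weight $2i$; in the second family give every coefficient the weight $2$. The mod $\ell$ monodromy is $\mathrm{Sp}_{2g}(\FF_\ell)$ by \cite{AC}, and the local monodromy is the transvection in a primitive vanishing cycle. So $\ell$ is admissible. The element $-1\in\Gm$ acts trivially on $U$ and by $-1$ on $\cM$. Since $\Gm$ is connected, this forces $H^1(U,\cM)=0$, and (1) follows.

For $k=1$, part (1) bounds the density of $\dim\Sel_\ell\ge2$ in $X_d(\FF_q)$ by $\ell/(\ell^2-1)$. As $\ell$ is arbitrary, \eqref{eq:dens} gives (2).

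For (3), choose $k$ with $m_k\ge2\ell^{nk}$. By the Paley--Zygmund inequality, the curves with $\dim\Sel_\ell>n$ have lower density at least $m_k^2/4m_{2k}$ in $X_d(\FF_q)$. This bound does not depend on $q$. By (2), most of these Jacobians have rank at most $1$ when $p$ is large. They have no rational $\ell$-torsion, so $\dim\Sha[\ell]\ge n$ for them.
\end{proof}

To prove the theorem we need an exponential bound on Betti numbers. The argument combines Katz's use of Euler characteristics \cite{K} with a specialization principle of the kind used by Wan and Zhang \cite{WZ}. From now on the coefficients lie in the fraction field of the Witt vectors of $F$, and $N=\dim V_d$.

\begin{lemma}\label{lm:betti}
There is a constant $C$ such that $\sum_n\dim H^n_c(X_d,L)\le C^d$.
\end{lemma}

\begin{proof}
For a perverse sheaf $P$ on $\PP^N$, let $\chi_i(P)$ and $b_i(P)$ be the Euler characteristic and the total Betti number of its perverse restriction to a generic $\PP^i$. We take them to be zero for $i<0$. The weak Lefschetz theorem and its dual give $b_i\le|\chi_i|+4b_{i-1}$. The number
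$$c_i=\chi_i+2\chi_{i-1}+\chi_{i-2}$$
is the Euler characteristic on $\PP^i$ minus two generic hyperplanes. It is nonnegative: after extending by $j_!$ across one hyperplane and by $Rj_*$ across the other, the cohomology lies in degree zero by Artin's theorem \cite[Lemma 3.3]{Bei}. So it suffices to bound the $c_i$ exponentially for $P=j_!L[N]$.

This sheaf extends over $\ZZ_p$, and $j$ is affine. Let $P_0$ and $P_\eta$ be its special and geometric generic fibers. Nearby and vanishing cycles are perverse \cite[\S4]{I}, so we have an exact sequence $0\to P_0\to\Psi P\to\Phi P\to0$ of perverse sheaves. By smooth base change $\Psi$ commutes with generic linear sections. Together with proper base change this gives
$$c_i(P_0)\le c_i(\Psi P)=c_i(P_\eta).$$

In characteristic zero, $|\chi_i(P_\eta)|=\rk L\cdot|\chi_c(X_d\cap\PP^i)|$, and $\rk L=\ell^{O(d)}$. Split $X_d\cap\PP^i$ into two pieces according to the degree of the polynomial $f=\Delta(\ph)$. Adjoin the inverse of its leading coefficient and the unique polynomials $h_1,h_2$ of minimal degrees with $h_1f+h_2f'=1$. This identifies each piece with a closed subvariety of an affine space of dimension $O(d)$, defined by equations of bounded degree. By \cite[\S1.1]{WZ}, a subvariety of $\Aff^n$ defined by equations of degree at most $e$ has total compactly supported Betti number less than $3(24e+12)^n$.
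\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Let $\ph\in X_d(\FF_q)$. It meets $\{\Delta=0\}$ transversally. So Definition \ref{def:fam}(2) and \cite[IX, \S11]{SGA7} show that the component groups of the N\'eron model of $J_\ph$ have order prime to $\ell$. In this situation $\Sel_\ell J_\ph=H^1(\PP^1_{\FF_q},j_*J_\ph[\ell])$, see \cite{C}. The geometric $H^0$ of this sheaf is lisse on $X_d$ and generically zero, hence zero. Thus $\Sel_\ell J_\ph$ is the group of Frobenius invariants in $H$, and the trace of Frobenius on $L$ at $\ph$ is $|\Sel_\ell J_\ph|^k$.

Frobenius acts on $H$ by an isometry, so it respects every $\la$-model. Its trace on $L^{\st}$ is therefore $m_k|S_q|^k$.

The sheaf $L/L^{\st}$ has finite monodromy and is geometrically self-dual. By Theorem \ref{thm:van} and Poincar\'e duality, its compactly supported cohomology vanishes in degrees at least $2N-cd$. The trace formula, Deligne's bound on weights and Lemma \ref{lm:betti} give
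$$\Big|\sum_{\ph\in X_d(\FF_q)}\big(|\Sel_\ell J_\ph|^k-m_k|S_q|^k\big)\Big|\le C^dq^{N-cd/2}.$$
The constants $c$ and $C$ do not depend on $q$. Take $p_0>C^{2/c}$ and divide by $|X_d(\FF_q)|$, using \eqref{eq:dens}.
\end{proof}

\begin{remark}
The family need not be closed under quadratic twists. For Jacobians of smooth plane curves of any degree at least $3$, every odd prime is admissible by \cite{Bea}. For any elliptic curve over $\QQ(T)$ with nonconstant $j$-invariant, regarded as a family over $\PP^1$, all large primes are admissible. The factor $|S_q|^k$ is the analogue of the contribution of marked points to the averages in \cite{BH}.
\end{remark}

\begin{thebibliography}{SGA7}
\bibitem[AC]{AC} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. \textbf{54} (1979), 318--327.

\bibitem[ACV]{ACV} D. Abramovich, A. Corti \& A. Vistoli, \emph{Twisted bundles and admissible covers}, Comm. Algebra \textbf{31} (2003), 3547--3618.

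\bibitem[Bea]{Bea} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. \textbf{1194} (1986), 8--18.

\bibitem[Bei]{Bei} A. Beilinson, \emph{On the derived category of perverse sheaves}, Lecture Notes in Math. \textbf{1289} (1987), 27--41.

\bibitem[BG]{BG} M. Bhargava \& B. Gross, \emph{The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point}, \texttt{arXiv:1208.1007}.

\bibitem[BH]{BH} M. Bhargava \& W. Ho, \emph{On average sizes of Selmer groups and ranks in families of elliptic curves having marked points}, \texttt{arXiv:2207.03309}.

\bibitem[BSW]{BSW} M. Bhargava, A. Shankar \& X. Wang, \emph{Geometry-of-numbers methods over global fields II: Coregular representations}, \texttt{arXiv:2604.16978}.

\bibitem[C]{C} K. \v Cesnavi\v cius, \emph{Selmer groups as flat cohomology groups}, J. Ramanujan Math. Soc. \textbf{31} (2016), 31--61.

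\bibitem[D]{D} Dao Van Thinh, \emph{Average size of 2-Selmer groups of Jacobians of hyperelliptic curves over function fields}, preprint, 2017.

\bibitem[EG]{EG} P. Etingof \& M. Gra\~na, \emph{On rack cohomology}, J. Pure Appl. Algebra \textbf{177} (2003), 49--59.

\bibitem[EL]{EL} J. Ellenberg \& A. Landesman, \emph{Homological stability for generalized Hurwitz spaces and Selmer groups in quadratic twist families over function fields}, \texttt{arXiv:2310.16286}.

\bibitem[EVW]{EVW} J. Ellenberg, A. Venkatesh \& C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. \textbf{183} (2016), 729--786.

\bibitem[FLR]{FLR} T. Feng, A. Landesman \& E. Rains, \emph{The geometric distribution of Selmer groups of elliptic curves over function fields}, \texttt{arXiv:2003.07517}.

\bibitem[Gi]{Gi} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996), 613--663.

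\bibitem[I]{I} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque \textbf{223} (1994), 9--57.

\bibitem[K]{K} N. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. \textbf{7} (2001), 29--44.

\bibitem[L]{L} A. Landesman, \emph{The geometric average size of Selmer groups over function fields}, \texttt{arXiv:1811.00966}.

\bibitem[LL]{LL} A. Landesman \& I. Levy, \emph{The stable homology of Hurwitz modules and applications}, \texttt{arXiv:2510.02068}.

\bibitem[P]{P} B. Poonen, \emph{Squarefree values of multivariable polynomials}, Duke Math. J. \textbf{118} (2003), 353--373.

\bibitem[PR]{PR} B. Poonen \& E. Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. \textbf{25} (2012), 245--269.

\bibitem[RT]{RT} B. Romano \& J. Thorne, \emph{$E_8$ and the average size of the 3-Selmer group of the Jacobian of a pointed genus-2 curve}, Proc. London Math. Soc. \textbf{122} (2021), 678--723.

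\bibitem[RW]{RW} O. Randal-Williams, \emph{Homology of Hurwitz spaces and the Cohen--Lenstra heuristic for function fields}, S\'eminaire Bourbaki, 2019.

\bibitem[SGA4]{SGA4} M. Artin, A. Grothendieck \& J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas, Tome 3}, Lecture Notes in Math. \textbf{305}.

\bibitem[SGA7]{SGA7} A. Grothendieck, P. Deligne \& N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique}, Lecture Notes in Math. \textbf{288}, \textbf{340}.

\bibitem[T]{T} B. Totaro, \emph{Configuration spaces of algebraic varieties}, Topology \textbf{35} (1996), 1057--1067.

\bibitem[WZ]{WZ} D. Wan \& D. Zhang, \emph{Betti number bounds for varieties and exponential sums}, \texttt{arXiv:2501.12623}.
\end{thebibliography}
\end{document}
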